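\documentclass{article}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{strategy}[theorem]{Strategy}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\qbar}{\overline{\mathbb Q}}
\newcommand{\Hh}{\mathrm H}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Lie}{\operatorname{Lie}}

\title{A Quantitative Period Theorem for CM Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a quantitative form of Grothendieck's period conjecture in weight zero for all CM abelian varieties. For a Galois CM field of degree $2n$, every nonzero value of an integer polynomial of degree $\delta\geq2$ and height $H$ in the associated normalized periods is at least $\exp(-C(\delta\log\delta)^n(\log H+\delta\log\delta))$ in absolute value. This is best possible up to the factors $\log\delta$. It follows that, on any CM abelian variety and in any codimension, a Betti class and a de Rham class which are polynomially close in terms of their heights are equal and Hodge. It also follows that $\Gamma(a)/\Gamma(b)$ has a finite irrationality exponent for all rationals $0<a<b<1$. The proof compares two abelian varieties whose CM types differ at one place. It is independent of the recently announced qualitative period theorem.
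\end{abstract}
\tableofcontents

\section{Introduction}
Grothendieck's period conjecture predicts which polynomials in the periods of a variety vanish. We ask how small the other values can be. Let $A$ be an abelian variety over $\qbar$. A \emph{normalized period} of $A$ is a number
\[
\pi^{-i/2}\int_\gamma\omega,\qquad \gamma\in\Hh_i(A,\Q),\quad\omega\in\Hh^i_{\dR}(A/\qbar),\quad i\geq0 .
\]
For even $i$ these are the periods of the weight zero motive $\Hh^i(A)(i/2)$.

\begin{theorem}[see Theorems \ref{measure} and \ref{transfer}]\label{main}
Let $E$ be a CM field of degree $2n$, Galois over $\Q$. Suppose that the simple factors of $A$ have complex multiplication by subfields of $E$, and let $x_1,\dots,x_m$ be normalized periods of $A$.
\begin{enumerate}
\item There is a constant $C$ with the following property. If $P\in\Z[X_1,\dots,X_m]$ has degree at most $\delta$, where $\delta\geq2$, and coefficients bounded by $H$, and if $P(x)\neq0$, then
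\begin{equation}\label{bound}
\log|P(x)|\geq-C(\delta\log\delta)^n(\log H+\delta\log\delta).
\end{equation}
\item There is such an $A$ with $n$ normalized periods $\theta_1,\dots,\theta_n$ for which \eqref{bound} holds for every $P\neq0$.
\end{enumerate}
\end{theorem}

For large $\delta$ and $\log H\geq\delta$, the box principle gives $P\neq0$ with $\log|P(\theta)|\leq-c\delta^n\log H$. Thus only the factors $\log\delta$ could be improved in part 2. In particular $\Q(\theta_1,\dots,\theta_n)$ has transcendence type at most $n+1+\varepsilon$ for every $\varepsilon>0$, and $n+1$ is the least possible value. No step of the proof is ineffective, but we do not compute $C$.

\subsection{De Rham-Betti Classes and Gamma Values}
A de Rham-Betti class is a Betti class which is also an algebraic de Rham class. The theorem shows that this property is detected at polynomial precision.

\begin{corollary}\label{drb}
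Let $A$ be as in Theorem \ref{main}. Fix bases of $\Hh^{2i}(A,\Q(i))$ and $\Hh^{2i}_{\dR}(A/\qbar)$, and a norm on $\Hh^{2i}(A,\C)$. Let $\gamma$ and $\omega$ be linear combinations of the first and second basis respectively. Suppose that their coefficients lie in a number field of degree at most $e$, have a common denominator at most $H$, and have all their conjugates bounded by $H$. Then either $\gamma=\omega$ is a $\qbar$-linear combination of Hodge classes, or
\[
\log\|\gamma-\omega\|\geq-Ce^{n+1}(\log2e)^n\log(2eH),
\]
where $C$ depends only on $A$, $E$, the bases and the norm.
\end{corollary}

\begin{corollary}\label{gamma}
Let $N\geq3$ and $n=\varphi(N)/2$. Part 1 of Theorem \ref{main} holds for the numbers $\Gamma(j/N)/\sqrt\pi$, $0<j<N$. For $0<a<b<1$ in $\frac1N\Z$, the number $x=\Gamma(a)/\Gamma(b)$ satisfies \eqref{bound} for every nonzero $P\in\Z[X]$. In particular it has a finite irrationality exponent and is not a $U$-number.
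\end{corollary}

We now compare with earlier work. De Rham-Betti classes were shown to be Hodge classes on products of elliptic curves in \cite{KSV,Ka}. Ji \cite{Ji} treated simple fourfolds of type IV and simple CM varieties of prime dimension. He points to polynomial relations of higher degree as the obstacle to going further, and this was our starting point.

In December 2026 OpenAI announced a general period theorem \cite{OA}, which we know through the accounts \cite{Wa,Xi}. According to them it determines all algebraic relations among CM periods and among Gamma values. We therefore claim no novelty for the qualitative assertions above. The argument described in \cite{Wa} passes to a limit along an ultrafilter, and no measure is reported in the parts of these accounts that we have consulted. We do not use it. Our contribution is the lower bounds.

Lower bounds for linear forms in the periods of $\Hh^1$ come from Baker's method; see \cite{HK,Ga}. The nonlinear measures known to us concern at most two independent periods: those of Chudnovsky \cite{Ch}, Philibert \cite{Pb} and Bruiltet \cite{Br} for an elliptic curve, the measures from Nesterenko's method \cite{NP}, and the approximation measures of Grinspan \cite{Gri}. For $n=1$, the bound \eqref{bound} has the shape of Fel'dman's measure for $\pi$ \cite{Fe}.

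\begin{remark}
The method sees only ratios of periods of equal weight. This is enough for all linear forms in the periods of a given $\Hh^i(A)$. It does not treat $\pi$ as an additional variable, so it gives no measure for $\Gamma(1/5)$ itself. We also prove nothing for varieties without complex multiplication.
\end{remark}

\subsection{Outline of the Proof}
Take two CM types of $E$ which differ at one place, and let $X$ be the product of the corresponding abelian varieties. The diagonal $\Lambda_0$ of its period lattice has rank $2n$. It lies in a complex subspace of dimension only $n+1$, so it is two real dimensions short of being a lattice there.

\begin{strategy}
We construct about $(JD)^{2n}$ entire functions on $\Lie X$ from theta functions of level $D$. They are polynomials of degree $J$ in a parameter $w\in\C^n$. Their Taylor coefficients up to order about $JD$ form a matrix which is injective for every $w$ near $\theta$ (Section \ref{secaux}). At $w=\theta$ the functions become quasi-periodic under $\Lambda_0$, and the matrix is extremely close to one of small rank (Section \ref{secsmall}). This produces polynomials of degree $O(J)$ and logarithmic height $O(DJ\log J)$ which can be as small as $\exp(-cDJ^{n+1})$ at $\theta$. Elimination theory then gives the measure (Section \ref{secmeasure}). The degree does not depend on $D$, and this is what makes \eqref{bound} linear in $\log H$.
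\end{strategy}

Several devices are classical. Periods were used to improve analytic estimates by Waldschmidt \cite{Wal}. Confining the parameters to additive variables of low degree follows Hirata-Kohno \cite{HK}. Expanding in algebraic local parameters is an idea of Chudnovsky, developed in \cite{DH,Ga}. Differentiating the coefficients of an auxiliary function to avoid a given zero also goes back to Chudnovsky; see \cite{P2,Di}. The final induction is that of Nesterenko and Philippon.

\subsection{Notation and Conventions}
\begin{enumerate}
\item We regard $\qbar$ as a subfield of $\C$, and write $x\sim y$ if $x/y\in\qbar^\times$.
\item The \emph{size} of a polynomial with algebraic integer coefficients is the largest absolute value of a conjugate of a coefficient.
\item The constants $c,c_0,c_1,\dots$ and those implied by $O$ and $\ll$ depend only on the fixed data. They never depend on $J$, $D$, $v$ or $w$.
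\end{enumerate}

\section{Periods of CM Abelian Varieties}
In this section we define the numbers $\theta_j$ and express all CM periods through them.

\begin{setup}\label{setupcm}
Let $E$ be a CM field of degree $2n$ with ring of integers $\mathcal O$. For a CM type $\Psi$, let $A_\Psi$ be a model over $\qbar$ of $\C^\Psi/\mathcal O$. The space $\Hh^1_{\dR}(A_\Psi/\qbar)$ has an eigenbasis $\omega_{\Psi,\sigma}$, indexed by the embeddings $\sigma:E\to\C$, with
\[
\int_a\omega_{\Psi,\sigma}=\sigma(a)\,p_\Psi(\sigma)\qquad(a\in\mathcal O).
\]
The class $\omega_{\Psi,\sigma}$ has type $(1,0)$ if $\sigma\in\Psi$ and type $(0,1)$ otherwise. By the Riemann relations we may scale the basis so that $p_\Psi(\sigma)p_\Psi(\bar\sigma)=2\pi\sqrt{-1}$. Fix CM types
\[
\Phi=\{\sigma_1,\sigma_2,\dots,\sigma_n\},\qquad\Phi'=\{\bar\sigma_1,\sigma_2,\dots,\sigma_n\},
\]
and put
\begin{equation}\label{deftheta}
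\theta_j=\frac{p_{\Phi'}(\sigma_j)}{p_\Phi(\sigma_j)}=\frac{p_\Phi(\bar\sigma_j)}{p_{\Phi'}(\bar\sigma_j)}=\frac{p_{\Phi'}(\sigma_j)\,p_\Phi(\bar\sigma_j)}{2\pi\sqrt{-1}}\qquad(1\leq j\leq n).
\end{equation}
These are normalized periods of $\Hh^2(A_\Phi\times A_{\Phi'})$.
\end{setup}

\begin{theorem}[Shimura, {\cite[Theorem 32.5]{Sh}}]\label{shimura}
There are nonzero numbers $q(\sigma,\tau)$, indexed by pairs of embeddings of $E$, such that for every CM type $\Psi$ and every $\gamma\in\operatorname{Aut}E$,
\[
p_\Psi(\sigma)\sim\sqrt\pi\prod_{\tau\in\Psi}q(\sigma,\tau),\qquad
q(\bar\sigma,\tau)\sim q(\sigma,\bar\tau)\sim q(\sigma,\tau)^{-1},\qquad
q(\sigma\gamma,\tau\gamma)\sim q(\sigma,\tau).
\]
\end{theorem}
Here $q(\sigma,\tau)$ is Shimura's symbol $p_E(\sigma,\tau)$, multiplied by $\sqrt\pi$ if $\sigma=\tau$ and divided by $\sqrt\pi$ if $\sigma=\bar\tau$. Put $q_j=q(\sigma_j,\sigma_1)$, so that $\theta_j\sim q_j^{-2}$.

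\begin{lemma}\label{monomial}
Suppose that $E$ is Galois, and put $\kappa_j=\sigma_1\sigma_j^{-1}\in\operatorname{Gal}(\sigma_1E/\Q)$. Then
\[
p_\Psi(\sigma)\sim\sqrt\pi\prod_{j=1}^nq_j^{\pm1},
\]
where the exponent of $q_j$ is $+1$ exactly when $\kappa_j\sigma\in\Psi$. For $A$ as in Theorem \ref{main}, every normalized period of $A$ is algebraic over $\Q(\theta)$.
\end{lemma}
\begin{proof}
The $\kappa_j$ represent the Galois group modulo complex conjugation. So $\Psi$ consists of one member of each pair $\{\kappa_j\sigma,\overline{\kappa_j\sigma}\}$. Taking $\gamma=\sigma^{-1}\sigma_j$ in Theorem \ref{shimura} gives $q(\sigma,\kappa_j\sigma)\sim q_j$, and the formula follows. A power of each simple factor of $A$ is isogenous to some $A_\Psi$. Hence $A$ is an isogeny factor of a product of varieties $A_\Psi$, and the last assertion follows from $\Hh^i=\wedge^i\Hh^1$.
\end{proof}

\section{The Auxiliary Functions}\label{secaux}
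In this section we construct the auxiliary functions, bound their order of vanishing, and estimate their Taylor coefficients. The field $E$ need not be Galois until Subsection \ref{secproof}.

\subsection{Construction}
\begin{setup}\label{setupX}
Put $X=A_\Phi\times A_{\Phi'}$ and $g=2n=\dim X$. The period lattice is $\Lambda=\mathcal O\times\mathcal O$, and $\Lambda_0\subset\Lambda$ denotes the diagonal. We identify $\Hh^1(X,\C)$ with $\operatorname{Hom}(\Lambda,\C)$. For $w\in\C^n$ and $1\leq j\leq n$ define
\[
\xi_j(w)=\omega_{\Phi',\sigma_j}-w_j\,\omega_{\Phi,\sigma_j},\qquad
\xi_{n+j}(w)=w_j\,\omega_{\Phi',\bar\sigma_j}-\omega_{\Phi,\bar\sigma_j}.
\]
These $g$ classes are linearly independent. Let $K_w$ be their span. By \eqref{deftheta},
\begin{equation}\label{diag}
\xi_i(\theta)\text{ vanishes on }\Lambda_0\qquad(1\leq i\leq g).
\end{equation}
Let $z_1,\dots,z_g$ be linear coordinates on $\Lie X$ defined over $\qbar$, and put $\partial_i=\partial/\partial z_i$. Fix a symmetric line bundle $L$ over $\qbar$ which gives a projectively normal embedding. Choose a $\qbar$-basis $\vartheta_0,\vartheta_1,\dots$ of its sections with $\vartheta_0(0)\neq0$, and regard these as theta functions. After multiplying them by the exponential of a quadratic polynomial, we may assume $\vartheta_0=1+O(|z|^3)$. Put $f_i=\vartheta_i/\vartheta_0$ and $\zeta_i=\partial_i\log\vartheta_0$.
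\end{setup}

\begin{lemma}\label{zeta}
The functions $\partial_if_j$ and $\partial_i\zeta_j$ lie in $\qbar[f]$, and the classes of the $dz_i$ and $d\zeta_i$ form a basis of $\Hh^1_{\dR}(X/\qbar)$.
\end{lemma}
\begin{proof}
This is classical. The ring $\qbar[f]$ is the coordinate ring of $\{\vartheta_0\neq0\}$, so it is stable under $\partial_i$. The function
\[
\frac{\vartheta_0(z+u+u')\,\vartheta_0(z)\,\vartheta_0(u)\,\vartheta_0(u')}{\vartheta_0(z+u)\,\vartheta_0(z+u')\,\vartheta_0(u+u')}
\]
is rational on $X^3$. Its divisor is defined over $\qbar$ and its value at $0$ is $1$, so it is defined over $\qbar$. Its logarithmic second derivative in $u_i,u'_j$ at $u=u'=0$ is $\partial_i\zeta_j(z)$. Thus the $d\zeta_i$ are differentials of the second kind over $\qbar$. The antilinear parts of their periods are given by the Hermitian form of $L$, which is nondegenerate. Hence they are independent modulo the $dz_i$.
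\end{proof}

Let $J\geq2$ and $D\geq1$ be integers. Write $\xi\in\Hh^1(X,\C)$ as the class of $dx_\xi$, where $x_\xi=\sum(a_iz_i+b_i\zeta_i)$. Define an operator on entire functions by
\[
\nabla_\xi=\sum_i(Da_iz_i+b_i\partial_i).
\]
For $\lambda\in\Lambda$ put $j_\lambda(z)=\vartheta_0(z+\lambda)/\vartheta_0(z)$ and $\lambda^*F(z)=j_\lambda(z)^{-D}F(z+\lambda)$. Since $\partial_i\log j_\lambda$ is the period of $d\zeta_i$ along $\lambda$, we have
\begin{equation}\label{comm}
\lambda^*\nabla_\xi=(\nabla_\xi+D\xi(\lambda))\,\lambda^*,\qquad
\nabla_\xi(\vartheta_0^D\phi)=\vartheta_0^D\Bigl(Dx_\xi\,\phi+\sum_ib_i\partial_i\phi\Bigr).
\end{equation}
Choose a basis $\mathcal B$ of $\Hh^0(X,L^D)$ consisting of monomials in the $\vartheta_i$, and write $\nabla_i=\nabla_{\xi_i(w)}$. Our auxiliary functions are
\[
F_{v,w}=\sum_{|a|\leq J}\ \sum_{\vartheta\in\mathcal B}v_{a,\vartheta}\,\nabla_1^{a_1}\cdots\nabla_g^{a_g}\vartheta,\qquad v\in\C^r,
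\]
where $r=\binom{J+g}{g}|\mathcal B|$. Thus $(JD)^{2n}\ll r\ll(JD)^{2n}$. By \eqref{diag} and \eqref{comm},
\begin{equation}\label{periodic}
\lambda^*F_{v,\theta}=F_{v,\theta}\qquad(\lambda\in\Lambda_0).
\end{equation}

\subsection{The Order of Vanishing}
The hypothesis $\Phi\neq\Phi'$ enters through the following lemma.

\begin{lemma}\label{stable}
Let $w\in(\C^\times)^n$. Every rational Hodge substructure $M\subset\Hh^1(X,\Q)$ satisfies $2\dim(M_\C\cap K_w)\leq\dim M$.
\end{lemma}
\begin{proof}
The function $\psi(M)=2\dim(M_\C\cap K_w)-\dim M$ satisfies $\psi(M+M')+\psi(M\cap M')\geq\psi(M)+\psi(M')$. So there is a largest $M$ at which it attains its maximum. The diagonal action of $E^\times$ preserves $K_w$, and hence preserves this $M$. As Hodge structures with an action of $E$, the spaces $\Hh^1(A_\Phi)$ and $\Hh^1(A_{\Phi'})$ are simple and not isomorphic. Thus $M$ is zero, one of these two, or their sum. The values of $\psi$ are then $0$, $-2n$ and $0$ respectively.
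\end{proof}

We use the following case of Philippon's zero estimate.

\begin{theorem}[{\cite[Th\'eor\`eme 2.1]{P1}}]\label{philippon}
Let $G=\mathbb G_a^g\times G_1$, where $G_1$ is a connected commutative complex algebraic group with a fixed projective embedding. Let $\Sigma\subset G$ be a finite subgroup and $\mathfrak w\subset\Lie G$ a subspace. Suppose that a polynomial of bidegree $(D_0,D_1)$, with $D_0,D_1\geq1$, is not identically zero on $G$ and vanishes along $\mathfrak w$ to order at least $\mu\geq1$ at every point of $\Sigma$. Then there is a connected algebraic subgroup $G'\neq G$ with
\[
\mu^s\,|\Sigma/(\Sigma\cap G')|\leq c\,D_0^{d_0}D_1^{d_1}.
\]
Here $s=\dim\mathfrak w/(\mathfrak w\cap\Lie G')$, the integer $d_1$ is the codimension of the image of $G'$ in $G_1$, and $d_0+d_1=\dim G/G'$. The constant $c$ depends only on $g$ and the embedded group $G_1$.
\end{theorem}

\begin{proposition}\label{zero}
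There is an integer $c_0\geq1$ such that, for all $w\in(\C^\times)^n$ and $v\neq0$, the function $F_{v,w}$ vanishes at $0$ to order at most $c_0JD$.
\end{proposition}
\begin{proof}
Suppose that the order is at least $\mu\geq1$. Replacing each $\nabla_i$ by $\nabla_i+Dy_i$ in the definition of $F_{v,w}$ gives an entire function $F(y,z)$, which is a polynomial of degree at most $J$ in $y\in\C^g$. Its terms of top degree in $y$ show that it is not zero. Write $\xi=(\xi_1(w),\dots,\xi_g(w))$. By \eqref{comm},
\[
F(y,z+\lambda)=j_\lambda(z)^DF(y+\xi(\lambda),z).
\]
Let $X^\natural=\Lambda_\C/\Lambda$ be the universal vector extension of $X$, with projection $\mathrm{pr}:\Lambda_\C\to\Lie X$, and put $G=\mathbb G_a^g\times X^\natural$. Then $\widetilde F(y,u)=F(y-\xi(u),\mathrm{pr}\,u)$ is a nonzero holomorphic section of the pull-back of $L^D$ to $G$. It is a polynomial of degree at most $J$ on the fibres of $G\to X$. It vanishes at $0$ to order at least $\mu$ along $\mathfrak w=\{(\xi(u),u):u\in\Lambda_\C\}$.

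Put $N=\lceil\sqrt J\rceil$ and $D_1=N^2D\geq J$. The section $[N]^*\widetilde F$ of $L^{D_1}$ has the same degree on the fibres, and it vanishes along $\mathfrak w$ to order at least $\mu$ on $\Sigma=G[N]$. Compactify $X^\natural$ to a projective bundle over $X$, with divisor $Z$ at infinity. Fix $e_1,e_2\geq1$ such that $L^{e_1}(e_2Z)$ gives a projectively normal embedding. The coefficient of each monomial in $y$ extends to a section of $L^{D_1}(JZ)$, which is algebraic. After multiplication by $\vartheta_0^{(e_1-1)D_1}$, our section is therefore a polynomial of bidegree $(J,D_1)$.

Let $G'$ be given by Theorem \ref{philippon}. Let $Y$ be its image in $X$, and put $d_2=\dim X/Y$, so that $d_2\leq d_1$. Since $\Sigma$ maps onto $(X/Y)[N]$, we obtain
\begin{equation}\label{zeroineq}
\mu^s\ll J^{d_0}N^{2(d_1-d_2)}D^{d_1}\ll J^{d_0+d_1-d_2}D^{d_1}.
\end{equation}

Let $\mathfrak a\subset\C^g\oplus\Hh^1(X,\C)$ be the annihilator of $\Lie G'$. It has dimension $d_0+d_1$ and meets the second summand in dimension $d_1$. We have $s=d_0+d_1-\dim\mathfrak k$, where
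\[
\mathfrak k=\Bigl\{(\alpha,\eta)\in\mathfrak a:\eta=-\sum_i\alpha_i\xi_i(w)\Bigr\}
\]
is the kernel of restriction to $\mathfrak w$. This kernel meets the second summand trivially, so $\dim\mathfrak k\leq d_0$.

The kernel of $G'\to Y$ is a vector group. Hence the period lattice of $G'$ is $0\times\Hh_1(Y,\Z)$, and every $(\alpha,\eta)\in\mathfrak a$ has $\eta\in\Hh^1(X/Y,\C)$. So $\mathfrak k$ embeds in $\Hh^1(X/Y,\C)\cap K_w$, and Lemma \ref{stable} gives $\dim\mathfrak k\leq d_2$.

Thus $s\geq d_1$ and $s\geq d_0+d_1-d_2\geq d_0$. As $G'\neq G$, it follows that $s\geq1$. Now \eqref{zeroineq} gives $\mu\ll JD$.
\end{proof}

\subsection{Arithmetic of the Taylor Coefficients}
Put $T=c_0JD$. Choose local parameters $t_1,\dots,t_g\in\qbar[f]$ at $0$, and a number field $k$ over which all the fixed data are defined.

\begin{proposition}\label{arith}
There is a positive integer $\Delta\leq\exp O(T\log J)$ with the following property. Write
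\[
\Delta\,F_{v,w}/\vartheta_0^D=\sum_\beta\ell_\beta(w;v)\,t^\beta .
\]
For $|\beta|\leq T$, the coefficients of the linear form $v\mapsto\ell_\beta(w;v)$ lie in $\mathcal O_k[w]$, and have degree at most $J$ and size at most $\exp O(T\log J)$.
\end{proposition}
\begin{proof}
Fix polynomial expressions in $f$ for the $\partial_if_j$ and $\partial_i\zeta_j$. By \eqref{comm} and induction, $\vartheta_0^{-D}\nabla_1^{a_1}\cdots\nabla_g^{a_g}\vartheta$ is a polynomial over $k$ of degree at most $J$ in $w$, at most $J$ in $(z,\zeta)$, and $O(D+J)$ in $f$. It has a denominator $c^J$, and under each embedding of $k$ the sum of the absolute values of its coefficients is at most $(c(D+J))^J$. Note that $J\log(D+J)\ll T\log J$.

The functions $f_i$, $\partial z_i/\partial t_j$ and $\partial\zeta_i/\partial t_j$ are algebraic power series in $t$. By Eisenstein's theorem, their coefficients of degree $m$ have denominator $c^{m+1}$ for a fixed integer $c$, and their conjugates are at most $\exp O(m+1)$. The series $z_i$ and $\zeta_i$ have no constant term. They satisfy the same bounds, with an extra denominator $m$ in degree $m$.

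Substitute these series and truncate at degree $T$. This multiplies sizes and denominators by $\exp O(T)$, apart from extra denominators $m_1\cdots m_j$ with $j\leq J$ and $\sum m_i\leq T$. If the $m_i$ are in decreasing order, then $m_i\leq T/i$. So all these products divide
\[
\prod_{i\leq J}\operatorname{lcm}(1,\dots,\lfloor T/i\rfloor)\leq\exp O(T\log J).\qedhere
\]
\end{proof}

By Proposition \ref{zero}, for $w\in(\C^\times)^n$ the forms $\ell_\beta(w;\cdot)$ with $|\beta|\leq T$ have no common zero other than $0$.

\section{Small Values at the Period Point}\label{secsmall}
We now show that at $w=\theta$ these forms almost vanish on a large subspace, and we turn this into a supply of small polynomials.

\subsection{A Large Subspace of Small Functions}
We need a Schwarz lemma of Bombieri-Lang type \cite{BL}.

\begin{lemma}\label{schwarz}
Let $\Lambda_1$ be a lattice of rank $2d$ in $\C^d$. There is $c>0$ such that the following holds for all large $\rho$. If an entire function $\phi$ vanishes to order at least $m$ at the points of $\Lambda_1$ of norm at most $\rho$, then
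\[
\sup_{|s|\leq1}|\phi(s)|\leq\exp(-cm\rho^2)\sup_{|s|\leq5\rho}|\phi(s)|.
\]
\end{lemma}
\begin{proof}
Let $|s|\leq1$ with $\phi(s)\neq0$. Let $\nu(u)$ be the volume of the divisor of $\phi$ in the ball of radius $u$ about $s$. Take disjoint balls of a fixed radius about the lattice points. By Lelong's inequality each ball about one of the given zeros contributes $\gg m$, so $\nu(2\rho)\gg m\rho^{2d}$. By Jensen's formula, the mean of $\log|\phi|$ on the sphere of radius $4\rho$ about $s$ exceeds $\log|\phi(s)|$ by a fixed positive multiple of $\int_0^{4\rho}\nu(u)u^{1-2d}\,du\gg m\rho^2$.
\end{proof}

Fix $\varepsilon=2^{-n-1}/[k:\Q]$, and give $\C^r$ its Hermitian norm.

\begin{proposition}\label{small}
There is $c_3>0$ such that, for all sufficiently large $J$ and all $D\geq1$, some subspace $\mathcal Z\subset\C^r$ of codimension at most $\varepsilon r$ satisfies
\[
|\ell_\beta(\theta;v)|\leq\exp(-c_3DJ^{n+1})\,\|v\|\qquad(v\in\mathcal Z,\ |\beta|\leq T).
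\]
\end{proposition}
\begin{proof}
Let $S\subset\Lie X=\C^\Phi\times\C^{\Phi'}$ be the subspace on which the two coordinates indexed by $\sigma_j$ agree, for $j=2,\dots,n$. It has dimension $n+1$ and contains $\Lambda_0$, which is discrete of rank $2n$. Choose $s_1,s_2\in S$ such that $\Lambda_1=\Lambda_0\oplus\Z s_1\oplus\Z s_2$ is a lattice in $S$. Write $z=(s,y)\in S\oplus\C^{n-1}$, and expand
\[
F=F_{v,\theta}=\sum_\gamma F_\gamma(s)\,y^\gamma.
\]

Put $m=c_1D$ and $R=\lfloor c_2J^{(n+1)/2}\rfloor$. We shall choose first a large integer $c_1$, then a small $c_2>0$, and then take $J$ large. Let $\mathcal Z$ consist of the $v$ for which every $F_\gamma$ with $|\gamma|\leq T$ vanishes to order at least $m$ at the points $a_1s_1+a_2s_2$, where $a_i\in\Z$ and $|a_i|\leq R$. Its codimension is at most
\[
(2R+1)^2m^{n+1}(T+1)^{n-1}\ll c_1^{n+1}c_2^2(JD)^{2n}.
\]
This is at most $\varepsilon r$ if $c_2$ is small in terms of $c_1$.

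Let $v\in\mathcal Z$. The condition imposed at a point $s_0$ says that $F$ lies in the ideal $(s-s_0)^m+(y)^{T+1}$ of the local ring at $(s_0,0)$. It is unaffected by multiplication by a unit. By \eqref{periodic} it therefore holds on all of $s_0+\Lambda_0$. Hence it holds at every point of $\Lambda_1$ of norm at most $\rho$, where $\rho$ is a fixed positive multiple of $R$.

On a ball of radius $O(R)$ the elements of $\mathcal B$ are at most $\exp O(DR^2)$. Shrink the radius by $1/J$ at each application of an operator $\nabla_i$. By Cauchy's inequality each application costs a factor $O(DR+J)$. For large $J$, the product of these factors and of $r$ is at most $\exp(DR^2)$. Cauchy's inequality in $y$, on the unit polydisc, now gives
\[
\sup_{|s|\leq5\rho}|F_\gamma(s)|\leq\exp(O(DR^2))\,\|v\|,
\]
with a constant independent of $c_1$ and $c_2$. If $c_1$ is large, Lemma \ref{schwarz} yields $|F_\gamma(s)|\leq\exp(-DR^2)\|v\|$ for $|s|\leq1$ and $|\gamma|\leq T$.

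It follows that the Taylor polynomial $F^{\leq T}$ of $F$ of degree $T$ is at most $\exp(O(T)-DR^2)\|v\|$ on a fixed neighbourhood of $0$. For $|\beta|\leq T$, the number $\ell_\beta(\theta;v)$ is the coefficient of $t^\beta$ in $\Delta F^{\leq T}/\vartheta_0^D$. So it is at most $\exp(O(T\log J)-DR^2)\|v\|$. Finally $T\log J\ll DJ\log J$, whereas $DR^2\gg DJ^{n+1}$.
\end{proof}

\subsection{Small Polynomials Avoiding a Given Point}
We view $\theta$ as the point $(1:\theta_1:\dots:\theta_n)$ of $\mathbb P^n$ and identify polynomials with their homogenizations. Following \cite[Chapter 3]{NP}, we write $h(Q)$ for the logarithmic height of a polynomial $Q$ over $k$, and $\operatorname{dist}$ for the projective distance. We put $\|Q\|_\theta=|Q(\theta)|/(|Q|\,|\theta|^{\deg Q})$, where $|Q|$ and $|\theta|$ are the maximum norms of the coefficients and of the homogeneous coordinates.

\begin{proposition}\label{poly}
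There are constants $c_4$ and $J_0$ with the following property. For $J\geq J_0$ and $D\geq1$ put
\[
W=c_4DJ\log J,\qquad U=c_3DJ^{n+1}.
\]
For every point $w^*$ with $\rho=\operatorname{dist}(w^*,\theta)\leq e^{-W}$, there is a polynomial $Q$ over $k$ with
\[
\deg Q\leq4J,\qquad h(Q)\leq W,\qquad Q(w^*)\neq0,\qquad\|Q\|_\theta\leq\max(\rho,e^{-U}).
\]
\end{proposition}
\begin{proof}
Restrict the forms $\ell_\beta(\theta;\cdot)$, $|\beta|\leq T$, to $\mathcal Z^\perp$. Among them choose a basis of their span with the largest volume, indexed by a set $B$. Then $|B|\leq\varepsilon r$. By Cramer's rule every restricted form is a combination of the chosen ones with coefficients bounded by $1$. Decomposing $v$ along $\mathcal Z^\perp\oplus\mathcal Z$ and using Proposition \ref{small}, we get
\begin{equation}\label{rows}
|\ell_\beta(\theta;v)|\leq\sum_{b\in B}|\ell_b(\theta;v)|+(r+1)e^{-U}\|v\|\qquad(v\in\C^r,\ |\beta|\leq T).
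\end{equation}

We seek $p\in\Z[w]^r$ of degree at most $J$ such that $\ell_b(w;p(w))=0$ identically for all $b\in B$. There are $r\binom{J+n}n$ unknowns. There are at most $[k:\Q]\,\varepsilon r\binom{2J+n}n$ equations over $\Z$, which is at most half as many. Siegel's lemma and Proposition \ref{arith} give a solution $p\neq0$ of size at most $\exp O(T\log J)$.

Since $W$ is large, $w^*$ lies in $(\C^\times)^n$ and $|w^*-\theta|\ll\rho$. Choose a multi-index $\alpha$ of least length with $\partial_w^\alpha p(w^*)\neq0$, and put $p^*=\partial_w^\alpha p/\alpha!$. This vector has integer coefficients and satisfies the same bounds as $p$. By Leibniz's rule and the minimality of $\alpha$, we have $\ell_b(w^*;p^*(w^*))=0$ for $b\in B$. Hence
\[
|\ell_b(\theta;p^*(\theta))|\leq\rho\exp O(T\log J)\qquad(b\in B).
\]
By Proposition \ref{zero}, there is $\beta$ with $|\beta|\leq T$ such that $Q_0(w)=\ell_\beta(w;p^*(w))$ does not vanish at $w^*$. It has degree at most $2J$ and size at most $\exp O(T\log J)$. By \eqref{rows},
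\[
|Q_0(\theta)|\leq\max(\rho,e^{-U})\exp O(T\log J).
\]
Take $Q=Q_0^2$. Liouville's inequality gives $|Q|\geq\exp(-O(T\log J))$, and therefore $\|Q\|_\theta\leq\max(\rho,e^{-U})^2\exp O(T\log J)$. It remains to choose $c_4$ large, and then $J_0$ so large that $U\geq W$.
\end{proof}

\section{The Measure and Its Consequences}\label{secmeasure}
In this section we prove a measure of algebraic independence for $\theta$ in every dimension, and deduce the results of the introduction.

\subsection{Elimination}
Let $I\subset k[X_0,\dots,X_n]$ be an unmixed homogeneous ideal whose zero set has dimension $d$, with $0\leq d<n$. Its Chow form defines a degree $\deg I$, a height $h(I)\geq0$ and an absolute value $|I(\theta)|$. We need the following properties.

\begin{lemma}[{\cite[Chapter 3, Propositions 4.8, 4.7, 4.13, 4.11]{NP}}]\label{elim}
\leavevmode
\begin{enumerate}
\item If $I=(P)$, then $\deg I=\deg P$, $h(I)\leq h(P)+O(\deg P)$ and $\log|I(\theta)|\leq\log\|P\|_\theta+O(\deg P)$.
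\item Let $\mathfrak p_j$ be the associated primes of $I$, and $m_j$ the exponents of its primary components. Then $\sum m_j\deg\mathfrak p_j=\deg I$, and
\[
\sum m_jh(\mathfrak p_j)\leq h(I)+O(\deg I),\qquad\sum m_j\log|\mathfrak p_j(\theta)|\leq\log|I(\theta)|+O(\deg I).
\]
\item Let $\mathfrak p$ be prime of dimension $d$, and let $\rho$ be the distance from $\theta$ to its zero set. Then
\[
\deg\mathfrak p\,\log\rho\leq\frac{\log|\mathfrak p(\theta)|+h(\mathfrak p)}{d+1}+O(\deg\mathfrak p).
\]
\item Let moreover $Q\notin\mathfrak p$. Put $\eta=\|Q\|_\theta$ if $\rho<\|Q\|_\theta$, and $\eta=|\mathfrak p(\theta)|$ otherwise. Put $b=h(\mathfrak p)\deg Q+(h(Q)+\deg Q)\deg\mathfrak p$. If $d\geq1$, there is an unmixed ideal $I'$ of dimension $d-1$ with
\[
\deg I'\leq\deg\mathfrak p\,\deg Q,\qquad h(I')\ll b,\qquad\log|I'(\theta)|\leq\log\eta+O(b).
\]
If $d=0$, then $0\leq\log\eta+O(b)$.
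\end{enumerate}
\end{lemma}

\begin{theorem}\label{measure}
Let $E$ be any CM field of degree $2n$, and define $\theta$ by \eqref{deftheta}. There is a constant $C$ such that every unmixed ideal $I$ of dimension $d<n$ and degree at most $\delta$, where $\delta\geq2$, satisfies
\[
\log|I(\theta)|\geq-C(\delta\log\delta)^{\frac{d+1}{n-d}}\bigl(h(I)+\delta\log\delta\bigr).
\]
In particular \eqref{bound} holds at $x=\theta$ for every nonzero $P\in\Z[X_1,\dots,X_n]$.
\end{theorem}
\begin{proof}
With $J,D,W,U$ as in Proposition \ref{poly}, put $\mathfrak t(I)=J^d(Jh(I)+W\deg I)$. We show by induction on $d$ that there is a constant $C_d$, independent of $J$ and $D$, such that
\begin{equation}\label{claim}
C_d\,\mathfrak t(I)\leq U\quad\Longrightarrow\quad\log|I(\theta)|\geq-C_d\,\mathfrak t(I).
\end{equation}

First let $\mathfrak p$ be prime of dimension $d$. Suppose that $K\mathfrak t(\mathfrak p)\leq U$ and $\log|\mathfrak p(\theta)|<-K\mathfrak t(\mathfrak p)$, where $K$ is a large constant. By part 3 of Lemma \ref{elim}, a zero $w^*$ of $\mathfrak p$ nearest to $\theta$ is at distance $\rho\leq e^{-W}$. Proposition \ref{poly} gives $Q\notin\mathfrak p$ with $\|Q\|_\theta\leq\max(\rho,e^{-U})$. In part 4 we then have $b\ll\mathfrak t(\mathfrak p)$ and
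\[
\log\eta\leq\max(\log|\mathfrak p(\theta)|,-U)\leq-K\mathfrak t(\mathfrak p).
\]
For $d=0$ this is impossible when $K$ is large. For $d\geq1$ we obtain $I'$ with $\mathfrak t(I')\leq c\,\mathfrak t(\mathfrak p)$ and $\log|I'(\theta)|\leq(c-K)\mathfrak t(\mathfrak p)$. This contradicts \eqref{claim} in dimension $d-1$ once $K>c+cC_{d-1}$. So \eqref{claim} holds for primes.

For general $I$, part 2 gives $\sum m_j\mathfrak t(\mathfrak p_j)\ll\mathfrak t(I)$. Summing the bounds for the $\mathfrak p_j$ proves \eqref{claim} with a larger constant.

Now take
\[
J=\bigl\lceil(c_5\,\delta\log\delta)^{1/(n-d)}\bigr\rceil,\qquad D=1+\Bigl\lceil\frac{h(I)}{\delta\log\delta}\Bigr\rceil .
\]
Then $U\geq c_3c_5\,J^{d+1}D\,\delta\log\delta$, whereas $\mathfrak t(I)\ll(\log c_5)\,J^{d+1}D\,\delta\log\delta$. For a large constant $c_5$ we have $J\geq J_0$ and the hypothesis of \eqref{claim} holds. Its conclusion is the stated bound. The last assertion follows from part 1 with $d=n-1$, since $\|P\|_\theta\leq|P(\theta)|$.
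\end{proof}

The measure passes to algebraic extensions and to algebraic coefficients.

\begin{theorem}\label{transfer}
Let $x_1,\dots,x_m$ be algebraic over $\Q(\theta)$. There is a constant $C$ with the following property. Let $P$ have degree at most $\delta$, where $\delta\geq2$, and size at most $H$, with coefficients in the ring of integers of a number field of degree at most $e$. Put $\Theta=e\delta\log(e\delta)$. If $P(x)\neq0$, then
\[
\log|P(x)|\geq-C\,\Theta^n(e\log H+\Theta).
\]
\end{theorem}
\begin{proof}
By Theorem \ref{measure}, $\qbar(\theta)$ is a rational function field. Fix a basis of $\qbar(\theta,x)$ over it. Multiplication by $x_i$ has a matrix $M_i/u$, where $u$ and the entries of $M_i$ are fixed polynomials in $\theta$ with algebraic integer coefficients. The norm of $u^\delta P(x)$ is
\[
P_1=\det\bigl(u^\delta P(M_1/u,\dots,M_m/u)\bigr).
\]
This is a nonzero polynomial in $\theta$ of degree $O(\delta)$ and size at most $\exp O(\log H+\delta)$, over a number field of degree $O(e)$. Writing the norm as a product of conjugates gives $|P_1(\theta)|\leq|P(x)|\exp O(\log H+\delta)$.

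Let $P_2$ be the product of the polynomials obtained from $P_1$ by the embeddings of that number field. It is a nonzero polynomial over $\Z$, of degree $O(e\delta)$ and size at most $\exp O(e\log H+e\delta)$. It satisfies $|P_2(\theta)|\leq|P(x)|\exp O(e\log H+e\delta)$. Apply Theorem \ref{measure} to $P_2$.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Its Corollaries}\label{secproof}
\begin{proof}[Proof of Theorem \ref{main}]
Part 1 follows from Lemma \ref{monomial} and Theorem \ref{transfer}. Part 2 is Theorem \ref{measure}, with $A=A_\Phi\times A_{\Phi'}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{drb}]
The coordinates of $\gamma-\omega$ in the Betti basis are polynomials of degree at most one in a fixed finite set of normalized periods. If $\gamma\neq\omega$, clear the denominator and apply Theorem \ref{transfer} to a nonzero coordinate.

Suppose that $\gamma=\omega$. We may replace $A$ by a product of varieties $A_\Psi$ of which it is an isogeny factor. The classes $\omega_{\Psi,\sigma}/p_\Psi(\sigma)$ form a basis of $\Hh^1(A,\Q)\otimes\qbar$, which the Galois group permutes through its action on $\sigma$. Let $b_I$ be a wedge product of $2i$ of these classes, and let $(i+m_j,i-m_j)$ be the Hodge type of $\kappa_jb_I$. By Lemma \ref{monomial}, the corresponding de Rham basis vector is a nonzero algebraic multiple of $\pi^i\prod_j\theta_j^{-m_j}\,b_I$.

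If $b_I$ occurs in $\gamma$, then $\prod_j\theta_j^{m_j}$ is algebraic, and so all $m_j$ vanish by Theorem \ref{measure}. Thus every Galois conjugate of $b_I$ has type $(i,i)$. The span of these conjugates is defined over $\Q$, so it is spanned by Hodge classes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gamma}]
Take for $E$ the $N$-th cyclotomic field. Let $\mathcal M\subset\C^\times$ be the group of numbers some positive power of which is an algebraic multiple of a monomial in the $q_j^{\pm1}$. By Theorem \ref{measure}, the exponent of $q_1$ defines a homomorphism $\nu:\mathcal M\to\Q$ which vanishes on $\qbar^\times$. For $a\in\frac1N\Z\setminus\Z$ with fractional part $\langle a\rangle$, put
\[
G(a)=\Gamma(\langle a\rangle)/\sqrt\pi,\qquad\chi(a)=1-2\langle a\rangle.
\]
The reflection formula gives $G(a)G(-a)\sim1$.

The simple factors of the Jacobian of the Fermat curve of degree $N$ have complex multiplication by subfields of $E$. If $a,b\in\frac1N\Z$ are positive and $a+b<1$, this curve has a holomorphic form over $\qbar$ whose nonzero periods are algebraic multiples of $\Gamma(a)\Gamma(b)/\Gamma(a+b)$; see Rohrlich's appendix to \cite{Gro}. Expanding this form in an eigenbasis shows that this number is $\sim p_\Psi(\sigma)$ for some $\Psi$ and some $\sigma\in\Psi$. By Lemma \ref{monomial},
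\[
\frac{G(a)G(b)}{G(a+b)}\in\mathcal M,\qquad\nu\Bigl(\frac{G(a)G(b)}{G(a+b)}\Bigr)=\chi(a)+\chi(b)-\chi(a+b),
\]
both sides of the equation being $1$. By reflection, the same two assertions hold whenever $a$, $b$ and $a+b$ are not integers.

Let $M$ be the denominator of $a$. Multiplying over $b=a,2a,\dots,(M-2)a$ gives $G(a)^M\in\mathcal M$ and $\nu(G(a)^M)=M\chi(a)$. Hence $G(a)$ is algebraic over $\Q(\theta)$, and Theorem \ref{transfer} proves the first assertion. For $0<a<b<1$ we have $\nu(\Gamma(a)/\Gamma(b))=2(b-a)\neq0$. So this quotient is transcendental, and Theorem \ref{transfer} applies to every nonzero polynomial in it.
\end{proof}

\end{document}
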